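\documentclass[10pt, a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\ch}{\mathfrak{c}}
\newcommand{\bi}{\mathbf{i}}
\DeclareMathOperator{\PP}{PP}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Dr}{Dr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\conv}{conv}

\title{Schubert Positivity for Coxeter Matroids}
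\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every Coxeter matroid has a homology class in the corresponding generalized flag variety, whether or not it comes from a torus orbit. We prove that the Schubert coefficients of this class are nonnegative, for every finite Coxeter group and every parabolic subgroup. In type $A$ this is the recently settled conjecture of Speyer and Berget--Fink. As a consequence, every valuated Coxeter matroid determines an effective tropical cycle for each Schubert class. These cycles are dual to its matroidal subdivision, multiply by the rules of Schubert calculus, and include the tropical linear spaces of type $A$. The proof is uniform in the type. It rests on a criterion for the Hodge--Riemann relations to hold outside the ample cone of a simplicial fan.
\end{abstract}

\maketitle

\section*{Introduction}

The torus $(\C^*)^n$ acts on the Grassmannian $\Gr(k,n)$, and the homology class of an orbit closure depends only on the matroid of the orbit. Speyer \cite{Spe09} and Fink--Speyer \cite{FS} expressed this class by a localization formula that makes sense for every matroid. Its coordinates in the Schubert basis are the \emph{Schubert coefficients} of the matroid. For a realizable matroid they count intersection points. For other matroids there is no variety, and the formula is a sum of rational functions with no visible sign.

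These numbers are basic to the geometry of the Dressian. One of them is the $\beta$-invariant, whose positivity bounds the number of maximal cells in a matroidal subdivision. Another is the multiplicity of a cell in a tropical linear space \cite{Spe08,Spe09,BEST}. That all of them are nonnegative was conjectured implicitly in \cite{Spe09} and explicitly by Berget and Fink \cite[Conjecture 9.13]{BF}. After partial results \cite{Ham,HSVV}, this is now a theorem: see Larson and Stapledon \cite{LS} for matroids, and Li \cite[Proposition 8.2]{Li} for all flag matroids.

Torus orbits in a generalized flag variety $G/P_G$ are described by \emph{Coxeter matroids} \cite{GS,BGW}. Gross, K\"uhn, and Luber \cite{GKL} used the quadrics of \cite{CDFS} to define a Dressian for each minuscule $G/P_G$, and showed that its points induce subdivisions into Coxeter matroid polytopes. They ask whether tropical linear spaces have analogues outside type $A$, how these would be related to the subdivisions, and what can be done without the minuscule hypothesis. In view of type $A$, we are led to two questions:
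\begin{itemize}
\item Are the Schubert coefficients of every Coxeter matroid nonnegative?
\item Which effective tropical cycles are dual to a Coxeter matroid subdivision?
\end{itemize}

Let $W$ be a finite reflection group with simple roots $\alpha_1,\dots,\alpha_n$, let $P$ be a standard parabolic subgroup, and let $\M\subseteq W/P$ be a Coxeter matroid. If its polytope $\Delta(\M)$ has full dimension, its Schubert coefficients are the constants
\[
d_w(\M)=\sum_{u\in W}\frac{x_u\,\sigma_w}{u\alpha_1\cdots u\alpha_n}.
\]
Here $\sigma_w$ is a $P$-invariant polynomial of degree $n$ representing a Schubert class, and $x_u\in\M$ is the vertex selected by the chamber of $u$. The general case is Definition \ref{def:coeff}. Our main result answers the first question.

\begin{maintheorem}[Theorem \ref{thm:positivity}]\label{main:A}
For every finite Coxeter group $W$, every standard parabolic subgroup $P$, and every Coxeter matroid $\M\subseteq W/P$, all Schubert coefficients $d_w(\M)$ are nonnegative.
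\end{maintheorem}

This covers all Delta-matroids, all symplectic and orthogonal matroids, and the exceptional types. It also covers $H_3$ and $H_4$, which have no flag variety. We are not aware of an earlier result of this kind outside type $A$, and our proof does not use the type $A$ case.

We turn to the second question. Let $W$ be a Weyl group and let $\mu$ be a height function on $W/P$ that induces a matroidal subdivision, for example a point of a minuscule Coxeter Dressian. Each cell $C$ has a dual polyhedron $C^*$. Put $L_w(\mu)=\sum d_w(C)\,C^*$, summed over the cells whose dimension is the degree of $\sigma_w$.

\begin{maintheorem}[Theorem \ref{thm:cycles} and Section \ref{sec:typeA}]\label{main:B}
Each $L_w(\mu)$ is an effective tropical cycle, and $\sigma_w\mapsto L_w(\mu)$ takes the cup product of $G/P_G$ to stable intersection. For $\Gr(k,n)$ and the top Chern class of the quotient bundle, $L_w(\mu)$ is the tropical linear space of $\mu$.
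\end{maintheorem}

Theorem \ref{main:A} is a consequence of a Hodge theory for Coxeter matroids. To $\M$ and a word $\bi$ in the simple reflections we attach a graded ring $A(\Sigma_{\M,\bi})$ and a convex cone $\K$ of elements of degree one. They are modeled on a bundle of Bott--Samelson varieties over a resolved orbit closure, and on its natural ample classes.

\begin{maintheorem}[Theorem \ref{thm:kahler}]\label{main:C}
For every Coxeter matroid $\M$ and every word $\bi$, all elements of $\K$ satisfy the hard Lefschetz theorem and the Hodge--Riemann relations on $A(\Sigma_{\M,\bi})$.
\end{maintheorem}

It follows that the Schubert classes of $\M$ satisfy Alexandrov--Fenchel inequalities (Corollary \ref{cor:AF}), as Bergman classes do by the work of Adiprasito, Huh, and Katz \cite{AHK}. The results closest to Theorem \ref{main:C} concern projective bundle rings. They are due to Larson and Partida \cite{LP}, with further work by Li and Zheng \cite{LZ} and Spink \cite{Spi}.

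As the notation suggests, $A(\Sigma_{\M,\bi})$ is the ring of a projective simplicial fan. The difficulty is that the elements of $\K$ are in general not convex on this fan. We overcome it with a statement about arbitrary simplicial fans. Given a vector $\xi$, a piecewise linear function orders the maximal cones by the values of its linear pieces at $\xi$. We call the function \emph{Morse at $\xi$} if piecewise polynomials satisfy a triangularity condition for this order (Definition \ref{def:morse}).

\begin{maintheorem}[Theorem \ref{thm:criterion}]\label{main:D}
Let $\K$ be a relatively open convex set of piecewise linear functions on a complete simplicial fan. If all elements of $\K$ are Morse at $\xi$ and one of them is strictly convex, then all of them satisfy the hard Lefschetz theorem and the Hodge--Riemann relations.
\end{maintheorem}

To prove this, we replace the powers of a class $\ell$ in the intersection form by $\exp(c\ell)$, and evaluate at $\xi$. As $c\to0$ we recover the Hodge--Riemann forms. As $c\to\infty$, the Morse condition makes a single term dominate each Gram determinant. A convexity property of the set where the forms have the correct signature lets us pass from large $c$ to small $c$. The only Hodge theory we assume for Theorems \ref{main:A}--\ref{main:D} is McMullen's theorem on simple polytopes.

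\subsection*{Further directions}
The following questions are not addressed here.
\begin{itemize}
\item Is there a combinatorial rule for $d_w(\M)$, or a criterion for its vanishing?
\item Do the $K$-theoretic Schubert coefficients of a Coxeter matroid alternate in sign? This should be relevant to bounding the full $f$-vector of a matroidal subdivision.
\end{itemize}

\section{Background on Coxeter Matroids}

In this section we fix notation for Schubert classes and for simplicial fans, and then define Schubert coefficients.

\subsection{Root Systems and Schubert Classes}
Let $\Phi$ be a finite reduced root system, not necessarily crystallographic, spanning a Euclidean space $V$ of dimension $n$. Write $s_\alpha$ for the reflection in a root $\alpha$, and $\check\alpha=2\alpha/\langle\alpha,\alpha\rangle$. Fix positive roots $\Phi^+$, with simple roots $\alpha_i$, simple reflections $s_i$, and fundamental weights $\omega_i$. A vector $\lambda$ is \emph{strictly dominant} if $\langle\lambda,\alpha_i\rangle>0$ for all $i$. The length of an element $w$ of the reflection group $W$ is denoted $|w|$. The longest element is $w_\circ$, and $N=|w_\circ|=|\Phi^+|$.

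We identify $V$ with its dual. Let $R$ be the ring of polynomial functions on $V$, and $I$ the ideal generated by the $W$-invariants of positive degree. The divided differences $\partial_if=(f-s_if)/\alpha_i$ preserve $I$. For a word $\bi=(i_1,\dots,i_m)$ put $\partial_\bi=\partial_{i_1}\cdots\partial_{i_m}$. If $\bi$ is a reduced word for $w^{-1}w_\circ$, then
\[
\sigma_w=\partial_\bi\Big(\frac1{|W|}\prod_{\alpha\in\Phi^+}\alpha\Big)
\]
has degree $|w|$ and does not depend on $\bi$. These polynomials form a basis of $R/I$. For a standard parabolic subgroup $P$, let $W^P$ be the set of shortest representatives of $W/P$. If $w\in W^P$, then $\sigma_w$ is $P$-invariant. For a Weyl group, the $\sigma_w$ with $w\in W^P$ represent the Schubert basis of $H^*(G/P_G)$. See \cite{BGG,Dem}, and \cite{Hil} for general $W$.

\begin{lemma}\label{lem:point}
If $\lambda$ is strictly dominant, then $\lambda^N\equiv c_\lambda\,\sigma_{w_\circ}$ modulo $I$ for some $c_\lambda>0$.
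\end{lemma}

\begin{proof}
The degree $N$ part of $R/I$ is spanned by $\delta=\prod_{\alpha\in\Phi^+}\alpha$. Consider the inner product $(f,g)=(f(\nabla)g)(0)$ on $R$. If $f$ is invariant of positive degree, then $f(\nabla)\delta$ is anti-invariant of degree less than $N$, and so it is zero. Hence $\delta$ is orthogonal to $I$. The claim follows from $(\delta,\delta)>0$ and $(\lambda^N,\delta)=N!\,\delta(\lambda)>0$.
\end{proof}

\subsection{Simplicial Fans}\label{sec:fans}
Let $\Sigma$ be a complete fan in a real vector space $E$ that is simplicial modulo its lineality space. Its \emph{rank} $d$ is the codimension of the lineality space, and rays are understood modulo that space. Let $F$ be the set of maximal cones. Each $p\in F$ is the set where $d$ independent linear forms are nonnegative. We call these forms the \emph{walls} of $p$. We scale them so that their exterior product is independent of $p$ up to sign, and write $e_p$ for their ordinary product. A vector $\xi\in E$ is \emph{regular} if no wall vanishes at it. The \emph{index} $\ind(p)$ is then the number of walls of $p$ that are negative at $\xi$.

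Let $\PP(\Sigma)$ be the graded ring of continuous piecewise polynomials $f=(f_p)_{p\in F}$, where each $f_p$ is regarded as a polynomial on all of $E$. Let $A(\Sigma)$ be its quotient by the ideal generated by the linear functions. For a ray $D$, let $x_D\in\PP^1(\Sigma)$ be positive on $D$ and zero on the other rays. We use the following standard facts \cite{Bil,Bri,FK}.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} The ring $\PP(\Sigma)$ is generated by the linear functions and the $x_D$. It is a free module over the ring of polynomials on $E$. For every regular $\xi$, the number of maximal cones of index $k$ is $\dim A^k(\Sigma)$.
\item\label{F2} For $f\in\PP^k(\Sigma)$, the sum $\sum_pf_p/e_p$ is a homogeneous polynomial of degree $k-d$, and is zero if $k<d$. It induces a map $\deg\colon A^d(\Sigma)\to\R$ for which $A(\Sigma)$ satisfies Poincar\'e duality.
\end{enumerate}

For $\ell\in\PP^1(\Sigma)$ we consider the following properties, each required for all $k\le d/2$.
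\begin{enumerate}
\item[(HL)] Multiplication by $\ell^{d-2k}$ is a bijection $A^k(\Sigma)\to A^{d-k}(\Sigma)$.
\item[(HR)] If $0\ne a\in A^k(\Sigma)$ and $\ell^{d-2k+1}a=0$, then $(-1)^k\deg(a^2\ell^{d-2k})>0$.
\end{enumerate}
If (HL) holds along a continuous path and (HR) holds at one of its points, then (HR) holds along the path, since the signatures of nondegenerate forms are locally constant.

\begin{theorem}[McMullen \cite{McM}; see also \cite{FK}]\label{thm:mcmullen}
Every strictly convex $\ell\in\PP^1(\Sigma)$ satisfies \textup{(HL)} and \textup{(HR)}.
\end{theorem}

\subsection{Coxeter Matroids and Their Schubert Coefficients}
Let $\omega$ be a dominant vector with stabilizer $P$, and identify $W/P$ with $W\omega$. A nonempty set $\M\subseteq W\omega$ is a \emph{Coxeter matroid} if each edge of $\Delta(\M)=\conv(\M)$ is parallel to a root.

Let $U\subseteq V$ be a subspace spanned by roots. The mirrors of $\Phi\cap U$ cut $V$ into a projective simplicial fan $\Sigma_U$ of rank $\dim U$. We call its maximal cones \emph{chambers}. As the walls of a chamber $\ch$ we take its system of simple roots $\Pi(\ch)\subseteq\Phi\cap U$.

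Suppose that $U$ contains all edge directions of $\Delta(\M)$. Then $\Sigma_U$ refines the normal fan of $\Delta(\M)$. So for every chamber $\ch$ there is a unique $x(\ch)\in\M$ that maximizes $\langle v,-\rangle$ on $\M$ for all $v\in\ch$. The next lemma contains everything about Coxeter matroids that the proof of Theorem \ref{main:A} requires.

\begin{lemma}\label{lem:folding}
There are elements $u(\ch)\in W$ with $u(\ch)\omega=x(\ch)$ such that, for every chamber $\ch$ and every $\alpha\in\Pi(\ch)$, one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $u(s_\alpha\ch)=u(\ch)$,
\item $u(s_\alpha\ch)=s_\alpha u(\ch)$ and $u(\ch)^{-1}\alpha\in\Phi^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $U=V$. Let $u(\ch)$ be the unique $u\in W$ such that $u\omega=x(\ch)$ and $u\gamma$ is nonnegative on $\ch$ for every positive root $\gamma\perp\omega$. Fix $\alpha\in\Pi(\ch)$, and write $u=u(\ch)$, $x=x(\ch)$, and $x'=x(s_\alpha\ch)$. Then $x-x'\in\R_{\ge0}\alpha$.

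If $x'\ne x$, then $x'=s_\alpha x$ and $\langle x,\alpha\rangle>0$, because $x$ and $x'$ have the same length. So $s_\alpha u$ has the properties defining $u(s_\alpha\ch)$. Moreover $\langle\omega,u^{-1}\alpha\rangle>0$, which gives (b).

If $x'=x$ and $\langle x,\alpha\rangle=0$, then again $u(s_\alpha\ch)=s_\alpha u$. The root $u^{-1}\alpha$ is orthogonal to $\omega$, and it is positive because $\alpha$ is nonnegative on $\ch$. This also gives (b).

If $x'=x$ and $\langle x,\alpha\rangle\ne0$, then none of the roots $u\gamma$ above equals $\pm\alpha$. They remain nonnegative on $s_\alpha\ch$, which gives (a).

For general $U$, choose $v_0\in U^\perp$ lying only on the mirrors of $\Phi\cap U$. The fans $\Sigma_U$ and $\Sigma_V$ agree near $v_0$. We assign to a chamber of $\Sigma_U$ the element attached to the chamber of $\Sigma_V$ that agrees with it near $v_0$.
\end{proof}

Fix such elements $u(\ch)$. The map $\rho\colon V\to V$ that equals $u(\ch)^{-1}$ on $\ch$ is continuous. We obtain a ring homomorphism
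\[
R\to\PP(\Sigma_U),\qquad f\mapsto f(\M)=f\circ\rho,\qquad f(\M)_\ch=u(\ch)f .
\]
It fixes $W$-invariant polynomials, so it induces a map $R/I\to A(\Sigma_U)$. If $f$ is $P$-invariant, then $u(\ch)f$ depends only on $x(\ch)$, and we denote it by $x(\ch)f$.

\begin{definition}\label{def:coeff}
Let $U$ be the span of the edge directions of $\Delta(\M)$, and let $w\in W^P$ satisfy $|w|=\dim U$. The \emph{Schubert coefficient} of $\M$ at $w$ is
\[
d_w(\M)=\deg\sigma_w(\M)=\sum_{\ch}\frac{x(\ch)\,\sigma_w}{\prod_{\alpha\in\Pi(\ch)}\alpha},
\]
where $\ch$ runs over the chambers of $\Sigma_U$.
\end{definition}

\begin{remark}\label{rem:integral}
Let $W$ be a Weyl group. Then $\Sigma_U$ is unimodular with respect to the coweight lattice. If $\M$ comes from a point of $G/P_G$, the toric variety of $\Sigma_U$ maps onto the closure of its torus orbit. Then $d_w(\M)$ is the intersection number of the orbit closure with $\sigma_w$, multiplied by the degree of this map. In type $A$ that degree is $1$.

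For arbitrary $\M$, the number $d_w(\M)$ is still an integer. Indeed, the equivariant Schubert class \cite{KK} is a function $u\mapsto\sum_if_i\cdot ug_i$ on $W$, with $f_i,g_i\in R$ and $\sum_if_i(0)g_i\equiv\pm\sigma_w$ modulo $I$, whose values are integer polynomials in the roots. So $\pm\sigma_w(\M)$ is represented by the integral piecewise polynomial $\sum_if_i\,g_i(\M)$.
\end{remark}

\section{Polarizing Vectors}\label{sec:polarizing}

This section uses only linear algebra. Let $F$ be a finite set, let $\epsilon_p$ for $p\in F$ be nonzero real numbers, and let
\[
0=H^{-1}\subseteq H^0\subseteq H^1\subseteq\dots\subseteq H^d=H^{d+1}=\dots=\R^F
\]
be subspaces with $H^1\cdot H^k\subseteq H^{k+1}$ for the coordinatewise product. For $\eta\in H^1$ define a symmetric bilinear form on $\R^F$ by
\[
G_\eta(a,b)=\sum_{p\in F}\frac{a_pb_p\exp(\eta_p)}{\epsilon_p}.
\]
Let $\tau_k(\eta)$ be the determinant of $G_\eta$ in a fixed basis of $H^k$, and put $\tau=\tau_0\cdots\tau_d$. Let $O^k_\eta$ be the space of vectors in $H^k$ that are $G_\eta$-orthogonal to $H^{k-1}$. If $\tau(\eta)\neq0$, then $H^k$ is the orthogonal direct sum of $O^0_\eta,\dots,O^k_\eta$.

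\begin{definition}
A vector $\eta\in H^1$ is \emph{polarizing} if $\tau(\eta)\ne0$ and $(-1)^kG_\eta$ is positive definite on $O^k_\eta$ for all $k$. We write $\Omega\subseteq H^1$ for the set of polarizing vectors.
\end{definition}

This condition prescribes the signature of $G_\eta$ on each $H^k$. Hence $\Omega$ is a union of connected components of the open set $\{\tau\ne0\}$.

\begin{proposition}\label{prop:convex}
Every connected component of $\Omega$ is convex, and each function $\log|\tau_k|$ is concave on it.
\end{proposition}

\begin{proof}
Let $\eta\in\Omega$ and $z\in H^1$. Choose a $G_\eta$-orthogonal basis $(b_i)$ of $\R^F$ with $b_i\in O^{k_i}_\eta$ and $G_\eta(b_i,b_i)=(-1)^{k_i}$. Put $z_{ij}=G_\eta(zb_i,b_j)=z_{ji}$. Let $\Gamma(t)$ be the Gram matrix of $G_{\eta+tz}$ on the $b_i$ with $k_i\le k$. Then
\[
\Gamma'(0)_{ij}=z_{ij},\qquad \Gamma''(0)_{ii}=G_\eta(zb_i,zb_i)=\sum_j(-1)^{k_j}z_{ij}^2,
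\]
where the last sum runs over the whole basis. Therefore
\[
\frac{d^2}{dt^2}\Big|_{t=0}\log|\tau_k(\eta+tz)|
=\operatorname{tr}\big(\Gamma^{-1}\Gamma''-(\Gamma^{-1}\Gamma')^2\big)\Big|_{t=0}
=\sum_{k_i\le k<k_j}(-1)^{k_i+k_j}z_{ij}^2 .
\]
Since $zb_i\in H^{k_i+1}$, we have $z_{ij}=0$ for $k_j>k_i+1$. Only the terms with $k_i=k$ and $k_j=k+1$ remain, so the sum is at most $0$. Thus every $\log|\tau_k|$, and hence $\log|\tau|$, is concave on each segment contained in $\Omega$.

Now let $\gamma\colon[0,1]\to\Omega$ be a path, and let $b>0$ be the minimum of $|\tau|$ along it. The set $T$ of all $t$ with $[\gamma(0),\gamma(t)]\subseteq\Omega$ is open and contains $0$. For $t\in T$, concavity gives $|\tau|\ge b$ on $[\gamma(0),\gamma(t)]$. The same bound then holds for $t$ in the closure of $T$. For such $t$ the segment lies in $\{\tau\ne0\}$ and meets $\Omega$, so it lies in $\Omega$. Hence $T$ is closed, and $T=[0,1]$.
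\end{proof}

\begin{remark}
The computation of the Hessian is a real form of the curvature formula for Hodge bundles, which underlies the pseudoconvexity of period domains in horizontal directions \cite{GrS}. Passing from a Lefschetz operator to its exponential is the construction of a nilpotent orbit \cite{CKS}. Here we apply both ideas to diagonal operators.
\end{remark}

\section{Hodge--Riemann Relations Beyond the Ample Cone}\label{sec:beyond}

Let $\Sigma$ be a fan of rank $d$ as in Section \ref{sec:fans}, and fix a regular vector $\xi$. For $f\in\PP(\Sigma)$ write
\[
\hat f=(f_p(\xi))_{p\in F}\in\R^F .
\]
Let $H^k$ be the space of all $\hat f$ with $f$ of degree at most $k$, and put $\epsilon_p=e_p(\xi)$. The product of the $\hat x_D$ over the rays $D$ of $p$ is a nonzero multiple of the $p$-th unit vector. So $H^d=\R^F$, and we are in the setting of Section \ref{sec:polarizing}.

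Fix a homogeneous basis $\Theta$ of $\PP(\Sigma)$ over the polynomial ring. By \ref{F1} it has $|F|$ elements. The vectors $\hat\theta$ with $\theta\in\Theta$ span $\R^F$, so they are a basis. Those of degree at most $k$ are a basis of $H^k$, which we use to define $\tau_k$. In particular,
\begin{equation}\label{eq:dim}
\dim H^k=|B_k|,\qquad\text{where } B_k=\{p\in F:\ind(p)\le k\}.
\end{equation}

\begin{definition}\label{def:morse}
A function $\ell\in\PP^1(\Sigma)$ is \emph{Morse at $\xi$} if the following holds for all $p\in F$ and all $k<\ind(p)$: whenever $a\in H^k$ satisfies $a_q=0$ for every $q$ with $\hat\ell_q>\hat\ell_p$, then also $a_p=0$.
\end{definition}

\begin{theorem}\label{thm:criterion}
Let $\K\subseteq\PP^1(\Sigma)$ be convex and open in its affine hull. Suppose that every element of $\K$ is Morse at $\xi$, and that some element of $\K$ is strictly convex. Then every element of $\K$ satisfies \textup{(HL)} and \textup{(HR)}.
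\end{theorem}

We prepare the proof by studying $c\hat\ell$ for small $c$, for strictly convex $\ell$, and for large $c$.

\subsection{Small Multiples}
Extend $\deg$ by zero to all degrees of $A=A(\Sigma)$. Define $\bar G_\ell(a,b)=\deg(ab\exp(\ell))$ on $A$, and let $\bar\tau_k(\ell)$ be its determinant on $A^{\le k}$ in the basis given by $\Theta$. This is a polynomial in $\ell$.

Let $\theta,\theta'\in\Theta$ have degrees $i$ and $j$. Expanding the exponential and using \ref{F2}, we get
\begin{equation}\label{eq:limit}
\lim_{c\to0^+}c^{\,i+j-d}\,G_{c\hat\ell}(\hat\theta,\hat\theta')=\bar G_\ell(\theta,\theta').
\end{equation}
Both sides vanish if $i+j>d$. The factor $c^{\,i+j-d}$ amounts to rescaling each basis vector of degree $i$ by $c^{\,i-d/2}$, which does not change signatures. Taking determinants, we find integers $\nu_k$, independent of $\ell$, such that
\begin{equation}\label{eq:limitdet}
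\lim_{c\to0^+}c^{-\nu_k}\tau_k(c\hat\ell)=\bar\tau_k(\ell).
\end{equation}

\begin{lemma}\label{lem:small}
Let $\ell\in\PP^1(\Sigma)$.
\begin{enumerate}[label=(\alph*)]
\item If $\bar\tau_k(\ell)\ne0$ for all $k$, then $\ell$ satisfies \textup{(HL)}.
\item If $\ell$ satisfies \textup{(HL)} and \textup{(HR)}, then $c\hat\ell$ is polarizing for all small $c>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $a\in A^k$ and $\ell^{d-2k}a=0$, then $\bar G_\ell(a,A^{\le k})=0$, so $a=0$. By Poincar\'e duality, injectivity implies bijectivity.

(b) The Lefschetz decomposition writes $A$ as a $\bar G_\ell$-orthogonal sum of subspaces with bases $a,\ell a,\dots,\ell^ra$. Here $a\in A^j$, $r=d-2j$, and $\deg(a^2\ell^r)=(-1)^j$. The Gram matrix of such a basis is $(-1)^j$ times
\[
\Big(\frac1{(r-i-i')!}\Big)_{0\le i,i'\le r},
\]
where entries with $i+i'>r$ are zero. After multiplying row $i$ by $(r-i)!$, the entry in column $i'$ is a monic polynomial of degree $i'$ evaluated at $r-i$. By Vandermonde's formula, the leading principal minor of size $i+1$ has sign $(-1)^{i(i+1)/2}$. So the Gram--Schmidt process replaces $\ell^ia\in A^{j+i}$ by a vector whose square has sign $(-1)^{j+i}$. Thus $\bar G_\ell$ is nondegenerate on every $A^{\le k}$, with the signature required of a polarizing vector. The claim follows from \eqref{eq:limit}.
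\end{proof}

\subsection{Strictly Convex Functions}
The next proof adapts the induction over rays used in \cite{McM,FK}.

\begin{proposition}\label{prop:ample}
If $\ell\in\PP^1(\Sigma)$ is strictly convex, then $c\hat\ell$ is polarizing for every $c>0$.
\end{proposition}

\begin{proof}
We use induction on $d$, the case $d=0$ being clear. Adding a linear function to $\ell$ multiplies $G_{c\hat\ell}$ by a positive number. So we may assume that $\ell=\sum_Db_Dx_D$ with all $b_D>0$.

By Theorem \ref{thm:mcmullen} and Lemma \ref{lem:small}, $c\hat\ell$ is polarizing for small $c$. If the claim fails, there is a smallest $c_0>0$ with $\tau(c_0\hat\ell)=0$, and $c\hat\ell$ is polarizing for $0<c<c_0$. Put $G=G_{c_0\hat\ell}$. Let $k$ be minimal with $\tau_k(c_0\hat\ell)=0$, and choose $0\ne a\in H^k$ with $G(a,H^k)=0$.

For a ray $D$, consider the star of $D$. This is a complete simplicial fan in $E$ of rank $d-1$, whose maximal cones correspond to the set $F_D$ of those $p\in F$ that contain $D$. The vector $\xi$ is regular for it, $\ell$ induces a strictly convex function on it, and its products of walls may be taken to be $e_p/(x_D)_p$. Denote its filtration by $H^j_D$ and its form at $c_0\ell$ by $G_D$. By \ref{F1}, restriction to $F_D$ maps $H^j$ onto $H^j_D$. Moreover,
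\[
G_D(a|_{F_D},b|_{F_D})=G(a,\hat x_Db)\qquad\text{for all } b\in\R^F .
\]
For $b\in H^{k-1}$ the right side vanishes, so $a|_{F_D}$ is orthogonal to $H_D^{k-1}$. By induction, $(-1)^kG(a,\hat x_Da)\ge0$, with equality only if $a|_{F_D}=0$. The sets $F_D$ cover $F$, and hence
\begin{equation}\label{eq:derivative}
(-1)^kG(a,\hat\ell a)>0 .
\end{equation}

By the choice of $k$, the form $G_{c\hat\ell}$ is nondegenerate on $H^{k-1}$ for $c$ near $c_0$. So there is a unique $a_c\in a+H^{k-1}$ lying in $O^k_{c\hat\ell}$. It depends smoothly on $c$, and $a_{c_0}=a$. The function $\varphi(c)=(-1)^kG_{c\hat\ell}(a_c,a_c)$ is nonnegative for $c<c_0$ and vanishes at $c_0$, so $\varphi'(c_0)\le0$. But $G(a,H^k)=0$ gives $\varphi'(c_0)=(-1)^kG(a,\hat\ell a)$, which contradicts \eqref{eq:derivative}.
\end{proof}

\subsection{Large Multiples}

\begin{lemma}\label{lem:large}
Let $Z\subseteq\PP^1(\Sigma)$ be a compact set of functions that are Morse at $\xi$. Then there is a number $c_1$ such that $\tau(c\hat\ell)\ne0$ for all $c\ge c_1$ and all $\ell\in Z$.
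\end{lemma}

\begin{proof}
Fix $k$. Call $B\subseteq F$ a \emph{basis} if the coordinates indexed by $B$ form a basis of the dual of $H^k$. By the Cauchy--Binet formula,
\[
\tau_k(c\hat\ell)=\sum_{B\text{ basis}}m_B\exp\Big(c\sum_{p\in B}\hat\ell_p\Big)
\]
with nonzero constants $m_B$.

Let $\ell$ be Morse at $\xi$, and let $B$ be a basis containing some $p$ with $\ind(p)>k$. On $H^k$, the $p$-th coordinate is a linear combination of the coordinates $q$ with $\hat\ell_q>\hat\ell_p$. One of these is not in the span of the coordinates in $B\setminus\{p\}$. Exchanging it for $p$ gives a basis with larger $\sum_{q\in B}\hat\ell_q$. So every basis that maximizes this sum is contained in $B_k$, and equals $B_k$ by \eqref{eq:dim}.

By compactness, the exponent of $B_k$ exceeds all others by at least a fixed positive multiple of $c$, uniformly on $Z$. Its term therefore dominates for large $c$.
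\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
Let $\ell_1\in\K$ be strictly convex. By Proposition \ref{prop:ample}, the ray $\R_{>0}\hat\ell_1$ lies in one component $\Omega_0$ of $\Omega$. In particular, $0$ is in the closure of $\Omega_0$.

Let $\ell\in\K$. Lemma \ref{lem:large}, applied to the segment $[\ell_1,\ell]$, shows that $c\hat\ell\in\Omega_0$ for all large $c$. By Proposition \ref{prop:convex}, the open set $\Omega_0$ is convex. Since its closure contains $0$, we conclude that
\[
c\hat\ell\in\Omega_0\qquad\text{for all } c>0\text{ and all }\ell\in\K .
\]

The polynomials $\bar\tau_k$ do not vanish at $\ell_1$, by the proof of Lemma \ref{lem:small}(b). So they have finitely many zeros on any line through $\ell_1$. Since $\K$ is relatively open, we can write $\ell=(1-t)\ell_1+t\ell_2$ with $0<t<1$, $\ell_2\in\K$, and $\bar\tau_k(\ell_2)\neq0$ for all $k$. The concavity of $\log|\tau_k|$ on $\Omega_0$ and \eqref{eq:limitdet} give
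\[
|\bar\tau_k(\ell)|\ge|\bar\tau_k(\ell_1)|^{1-t}\,|\bar\tau_k(\ell_2)|^t>0 .
\]
By Lemma \ref{lem:small}(a), (HL) holds on all of $\K$. Since (HR) holds at $\ell_1$, it also holds on all of $\K$.
\end{proof}

\subsection{A Divisibility Criterion}
We will check the Morse condition one linear factor at a time. The counting argument below comes from the Morse theory on graphs of Guillemin and Zara \cite{GZ}. Let $e_p^-$ be the product of the walls of $p$ that are negative at $\xi$. It has degree $\ind(p)$.

\begin{lemma}\label{lem:divisible}
Let $V\subseteq E$ be a subspace containing $\xi$, and let $\ell\in\PP^1(\Sigma)$. Suppose that for all $p\in F$ and $f\in\PP(\Sigma)$ the following holds: if $f_q|_V=0$ for every $q$ with $\hat\ell_q>\hat\ell_p$, then $e_p^-|_V$ divides $f_p|_V$. Then $\ell$ is Morse at $\xi$.
\end{lemma}

\begin{proof}
Let $R$ be the ring of polynomials on $V$, and let $\mathcal H\subseteq R^F$ be the image of $\PP(\Sigma)$ under $f\mapsto(f_p|_V)_p$. The image of $\Theta$ generates $\mathcal H$ over $R$. It is linearly independent over $R$, because its values at $\xi$ form a basis of $\R^F$. By \ref{F1}, $\mathcal H$ therefore has the same Hilbert series as $\bigoplus_p(e_p^-|_V)R$.

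Fix $p\in F$. List $F$ as $p_1,p_2,\dots$ with weakly decreasing values of $\hat\ell$, placing $p$ first among the cones with its value. Let $\mathcal H_i$ consist of the elements of $\mathcal H$ that vanish at $p_1,\dots,p_{i-1}$. By hypothesis, the coordinate $p_i$ embeds $\mathcal H_i/\mathcal H_{i+1}$ into $(e^-_{p_i}|_V)R$. Comparing Hilbert series shows that all these embeddings are surjective.

Evaluating at $\xi$, we obtain for every $i$ a vector in $H^{\ind(p_i)}$ whose first nonzero coordinate is $p_i$. By \eqref{eq:dim}, those with $p_i\in B_k$ form a basis of $H^k$. So the first nonzero coordinate of any nonzero $a\in H^k$ belongs to $B_k$. If $k<\ind(p)$, it cannot be $p$, and this is the Morse condition.
\end{proof}

\section{Bott--Samelson Fans of Coxeter Matroids}\label{sec:BS}

In this section we prove Theorems \ref{main:A} and \ref{main:C}. Fix a Coxeter matroid $\M$, a subspace $U$, and elements $u(\ch)$ as in Lemma \ref{lem:folding}. Fix also a word $\bi=(i_1,\dots,i_m)$, and abbreviate $\beta_j=\alpha_{i_j}$ and $t_j=s_{i_j}$.

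\subsection{The Fan}
The following is a version, relative to $\Sigma_U$, of the toric model of a Bott--Samelson variety due to Grossberg and Karshon \cite{GK}. On $E=V\times\R^m$, with coordinates $(v,z_1,\dots,z_m)$, define piecewise linear maps $\rho_j\colon E\to V$ and $y_j\colon E\to\R$ by
\[
\rho_0=\rho(v),\qquad y_j=z_j-\langle\beta_j,\rho_{j-1}\rangle,\qquad \rho_j=\rho_{j-1}+\max(y_j,0)\,\check\beta_j .
\]
Let $\Sigma_{\M,\bi}$ be the fan with maximal cones
\[
\{v\in\ch,\ \varepsilon_1y_1\ge0,\ \dots,\ \varepsilon_my_m\ge0\},
\]
where $\ch$ is a chamber of $\Sigma_U$ and $\varepsilon\in\{\pm1\}^m$. It arises from $\Sigma_U$ in $m$ steps. Each step multiplies the fan by a line and cuts the result along the graph of a piecewise linear function. So $\Sigma_{\M,\bi}$ is complete and simplicial, of rank $\dim U+m$. As walls we may take $\Pi(\ch)$ together with the linear pieces of the $\varepsilon_jy_j$, since the latter are triangular in $z$ with diagonal entries $\pm1$.

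We label a maximal cone by its \emph{gallery} $p=(\ch;u_0,\dots,u_m)$. Here $u_0=u(\ch)$, and $u_j$ equals $u_{j-1}$ if $\varepsilon_j=-1$ and $u_{j-1}t_j$ if $\varepsilon_j=1$. The galleries are exactly the tuples with
\begin{equation}\label{eq:gallery}
u_0=u(\ch)\qquad\text{and}\qquad u_{j-1}\{1,t_j\}=u_j\{1,t_j\}\quad(1\le j\le m).
\end{equation}
Identify $V$ with $V\times\{0\}$. By induction on $j$, the linear pieces on $p$ satisfy
\begin{equation}\label{eq:restrict}
(\rho_j)_p|_V=u_j^{-1}\qquad\text{and}\qquad(\varepsilon_jy_j)_p|_V=u_j\beta_j .
\end{equation}
So the walls of $p$ restrict on $V$ to the roots in $\Pi(\ch)$ and the roots $u_1\beta_1,\dots,u_m\beta_m$. Repetitions may occur in this list.

For $f\in R$ put $f^{(j)}=f\circ\rho_j\in\PP(\Sigma_{\M,\bi})$. By \eqref{eq:restrict}, its piece on $p$ restricts to $u_jf$ on $V$. For $\lambda\in V$ we have
\begin{equation}\label{eq:step}
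\lambda^{(j)}=\lambda^{(j-1)}+\langle\lambda,\check\beta_j\rangle\max(y_j,0).
\end{equation}
The functions $x_D$ of $\Sigma_{\M,\bi}$ are those of $\Sigma_U$ and the $\max(\pm y_j,0)$. By \ref{F1} and \eqref{eq:step}, the ring $\PP(\Sigma_{\M,\bi})$ is thus generated by $\PP^1(\Sigma_U)$, the $z_j$, and the $\lambda^{(j)}$ with $\lambda\in V$.

\begin{definition}
Let $\K\subseteq\PP^1(\Sigma_{\M,\bi})$ be the set of all functions
\[
h+\lambda_0^{(0)}+\lambda_1^{(1)}+\dots+\lambda_m^{(m)},
\]
where $h\in\PP^1(\Sigma_U)$ is strictly convex and $\lambda_0,\dots,\lambda_m$ are strictly dominant.
\end{definition}

\subsection{The Hodge--Riemann Relations}

\begin{theorem}\label{thm:kahler}
Every element of $\K$ satisfies \textup{(HL)} and \textup{(HR)} on $A(\Sigma_{\M,\bi})$.
\end{theorem}

\begin{proof}
We verify the hypotheses of Theorem \ref{thm:criterion}. The set $\K$ is a linear image of an open convex cone, so it is convex and relatively open.

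It also contains a strictly convex function. Start with a strictly convex $h$, and choose $\lambda_0,\lambda_1,\dots,\lambda_m$ successively small enough. At step $j\geq 1$, the function $\lambda_j^{(j)}$ bends convexly along $y_j=0$ by \eqref{eq:step}. If $\lambda_j$ is small, it does not destroy strict convexity across the other cones of codimension one.

Choose $\xi\in V$ on no mirror of $\Phi$. It is regular for $\Sigma_{\M,\bi}$ by \eqref{eq:restrict}. Let $\ell=h+\sum_i\lambda_i^{(i)}\in\K$. It remains to check the hypothesis of Lemma \ref{lem:divisible} for the subspace $V\subseteq E$.

Fix a gallery $p=(\ch;u_0,\dots,u_m)$ and a root $\alpha$ with $\langle\alpha,\xi\rangle<0$. Suppose that exactly $k$ walls of $p$ restrict to $\alpha$ on $V$. Distinct roots that are negative at $\xi$ are not proportional. So it suffices to prove the following:
\begin{equation}\label{eq:claim}
\text{if } f_q|_V=0\text{ whenever }\hat\ell_q>\hat\ell_p,\text{ then }\alpha^k\text{ divides } f_p|_V .
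\end{equation}

\emph{Step 1: a cube of galleries.}
For $0\le j\le m$, let $j^+$ be the smallest $i>j$ with $u_i\beta_i=\pm\alpha$, or $m+1$ if there is none. To each of the $k$ walls we attach a \emph{move} and a set of indices, its \emph{block}.
\begin{itemize}
\item If $u_j\beta_j=\alpha$, the block is $\{j,\dots,j^+-1\}$. The move replaces $u_i$ by $s_\alpha u_i$ for all $i$ in the block.
\item If $\alpha\in\Pi(\ch)$, the block is empty in case (a) of Lemma \ref{lem:folding}, and is $\{0,\dots,0^+-1\}$ in case (b). The move replaces $\ch$ by $s_\alpha\ch$, and $u_i$ by $s_\alpha u_i$ for all $i$ in the block.
\end{itemize}
The blocks are pairwise disjoint. Number the moves $1,\dots,k$. For $T\subseteq\{1,\dots,k\}$, let $p_T$ be the result of applying the moves in $T$ to $p$.

We claim that $p_T$ is a gallery. The first condition in \eqref{eq:gallery} holds by Lemma \ref{lem:folding}. The condition at $i$ is clear if both or neither of $u_{i-1}$ and $u_i$ are changed. If exactly one is changed, then $u_i\beta_i=\pm\alpha$. In that case $s_\alpha u_i=u_it_i$, so $s_\alpha$ preserves the coset $u_i\{1,t_i\}$, and the condition holds as well.

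\emph{Step 2: $u_i^{-1}\alpha\in\Phi^+$ for every $i$ in a block.}
If the block starts at $j\geq1$, then $u_j^{-1}\alpha=\beta_j$ is positive. If it starts at $0$, then $u_0^{-1}\alpha$ is positive by Lemma \ref{lem:folding}(b). Let $i$ be a later index of the block, and assume that $\gamma=u_{i-1}^{-1}\alpha$ is positive. Since $u_{i-1}\beta_i=\pm u_i\beta_i\neq\pm\alpha$, we have $\gamma\ne\beta_i$. The simple reflection $t_i$ permutes $\Phi^+\setminus\{\beta_i\}$. Hence $u_i^{-1}\alpha\in\{\gamma,t_i\gamma\}$ is positive.

\emph{Step 3: functions of degree one are affine on the cube.}
For every $g\in\PP^1(\Sigma_{\M,\bi})$ there are real numbers $c_1(g),\dots,c_k(g)$ such that
\begin{equation}\label{eq:affine}
g_{p_T}|_V=g_p|_V-\sum_{b\in T}c_b(g)\,\alpha\qquad\text{for all }T .
\end{equation}
It is enough to check this on generators. The $z_j$ restrict to zero. If $g\in\PP^1(\Sigma_U)$, only the move that changes $\ch$ contributes. We have $g_{s_\alpha\ch}=g_\ch-c\alpha$ for some $c$, and $c>0$ if $g$ is strictly convex. If $g=\lambda^{(i)}$, only the move whose block contains $i$ contributes, with coefficient $\langle u_i\lambda,\check\alpha\rangle$. By Step 2, this coefficient is positive if $\lambda$ is strictly dominant.

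Every move changes $\ch$ or has a nonempty block. Therefore $c_b(\ell)>0$ for all $b$. Since $\langle\alpha,\xi\rangle<0$, we get
\begin{equation}\label{eq:higher}
\hat\ell_{p_T}>\hat\ell_p\qquad\text{for all }T\neq\emptyset .
\end{equation}

\emph{Step 4: divisibility.}
Every $f\in\PP(\Sigma_{\M,\bi})$ is a polynomial in elements of degree one. By \eqref{eq:affine}, there is a polynomial $\psi\in R[X_1,\dots,X_k]$ such that $f_{p_T}|_V$ is the value of $\psi$ at $X_b=\alpha$ for $b\in T$ and $X_b=0$ for $b\notin T$. In the alternating sum
\[
\sum_{T}(-1)^{|T|}f_{p_T}|_V,
\]
each monomial of $\psi$ that omits one of the variables contributes zero. So the sum is divisible by $\alpha^k$. Under the hypothesis of \eqref{eq:claim}, the sum equals $f_p|_V$ by \eqref{eq:higher}. This proves \eqref{eq:claim} and the theorem.
\end{proof}

\begin{remark}
When $U=0$, the congruences of Step 4 are of the kind that describe the equivariant cohomology of a Bott--Samelson variety \cite{Har}. The Coxeter matroid enters only through the move that changes $\ch$.
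\end{remark}

\subsection{Positivity of the Schubert Coefficients}

\begin{lemma}\label{lem:push}
Let $w\in W$, let $\bi$ be a reduced word for $w^{-1}w_\circ$, and let $\lambda$ be strictly dominant. For every $g\in\PP(\Sigma_U)$ that is homogeneous of degree $\dim U-|w|$,
\[
\deg_{\Sigma_{\M,\bi}}\big(g\cdot(\lambda^{(m)})^N\big)=c_\lambda\deg_{\Sigma_U}\big(g\cdot\sigma_w(\M)\big).
\]
\end{lemma}

\begin{proof}
Since $m=N-|w|$, the class on the left has top degree. Its degree is the constant given by \ref{F2}, and we may compute it after restricting to $V$. By \eqref{eq:restrict}, it equals
\[
\sum_{(\ch;u_0,\dots,u_m)}\frac{g_\ch}{\prod_{\alpha\in\Pi(\ch)}\alpha}\cdot\frac{u_m(\lambda^N)}{u_1\beta_1\cdots u_m\beta_m}.
\]
For $f\in R$, summing $u_jf/u_j\beta_j$ over $u_j\in\{u_{j-1},u_{j-1}t_j\}$ gives $u_{j-1}(\partial_{i_j}f)$. Summing over $u_m,\dots,u_1$ in turn, we obtain $\deg_{\Sigma_U}\big(g\cdot(\partial_\bi\lambda^N)(\M)\big)$. By Lemma \ref{lem:point}, we have $\partial_\bi\lambda^N\equiv c_\lambda\sigma_w$ modulo $I$, and $I$ maps to zero in $A(\Sigma_U)$.
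\end{proof}

\begin{theorem}\label{thm:positivity}
Let $\M\subseteq W/P$ be a Coxeter matroid, and let $w\in W^P$ satisfy $|w|=\dim\Delta(\M)$. Then $d_w(\M)\ge0$.
\end{theorem}

\begin{proof}
Let $U$ be the span of the edge directions of $\Delta(\M)$, and choose $\bi$ and $\lambda$ as in Lemma \ref{lem:push}. The fan $\Sigma_{\M,\bi}$ has rank $N$. By (HR) in degree zero, $\deg(\ell^N)>0$ for all $\ell\in\K$. Since $\lambda^{(m)}$ lies in the closure of $\K$, Lemma \ref{lem:push} with $g=1$ gives
\[
c_\lambda\,d_w(\M)=\deg\big((\lambda^{(m)})^N\big)\ge0 . \qedhere
\]
\end{proof}

The convex elements of $\PP^1(\Sigma_V)$ are the support functions of the polytopes whose edges are parallel to roots.

\begin{corollary}\label{cor:AF}
Let $\M\subseteq W/P$ be a Coxeter matroid, and let $w\in W^P$ with $k=n-|w|\ge2$. Let $h_1,\dots,h_k\in\PP^1(\Sigma_V)$ be convex, and put $\Psi=\sigma_w(\M)\,h_3\cdots h_k$. Then
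\[
\deg(\Psi h_1h_2)^2\ge\deg(\Psi h_1^2)\deg(\Psi h_2^2).
\]
\end{corollary}

\begin{proof}
Take $U=V$, with $\bi$ and $\lambda$ as in Lemma \ref{lem:push}, so that $\Sigma_{\M,\bi}$ has rank $d=N+k$. By a theorem of Cattani \cite{Cat}, if (HL) and (HR) hold on a relatively open convex cone, then they remain true when powers of one element are replaced by products of elements of the cone. In degree one, Theorem \ref{thm:kahler} therefore gives
\[
\deg(\ell_1\ell_2\ell_3\cdots\ell_d)^2\ge\deg(\ell_1^2\ell_3\cdots\ell_d)\deg(\ell_2^2\ell_3\cdots\ell_d)
\]
for all $\ell_1,\dots,\ell_d\in\K$. By continuity the same holds on the closure of $\K$. Apply this to $h_1,\dots,h_k$ and $N$ copies of $\lambda^{(m)}$, and use Lemma \ref{lem:push}.
\end{proof}

\section{Tropical Schubert Cycles}\label{sec:tropical}

We now return to Dressians. Throughout this section $W$ is a Weyl group, and tropical cycles in $V$ are taken with respect to the coweight lattice. We refer to \cite{MS} for balancing and stable intersection.

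\subsection{The Cycles of a Valuated Coxeter Matroid}
Let $\mu\colon W\omega\to\R\cup\{\infty\}$ be a function that is not identically $\infty$. For $v\in V$, let $\M_v$ be the set of $x\in W\omega$ that maximize $\langle v,x\rangle-\mu(x)$. The polytopes $\Delta(\M_v)$ are the cells of the subdivision induced by $\mu$. We assume that every $\M_v$ is a Coxeter matroid. By \cite[Section 2]{GKL}, this holds for all points of the minuscule Coxeter Dressians $\Dr(\Phi,P)$.

We identify a cell $C$ with its vertex set. Its dual polyhedron $C^*=\{v:C\subseteq\M_v\}$ has codimension $\dim C$.

\begin{definition}
For $w\in W^P$, the \emph{tropical Schubert cycle} $L_w(\mu)$ is the weighted polyhedral complex that gives weight $d_w(C)$ to $C^*$, for each cell $C$ of dimension $|w|$.
\end{definition}

\begin{theorem}\label{thm:cycles}
The complex $L_w(\mu)$ is balanced, and its weights are nonnegative integers. If $\sigma_{w'}\sigma_{w''}=\sum_wc^w_{w'w''}\,\sigma_w$ in $H^*(G/P_G)$, then the stable intersection of $L_{w'}(\mu)$ and $L_{w''}(\mu)$ is $\sum_wc^w_{w'w''}\,L_w(\mu)$.
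\end{theorem}

\begin{proof}
The weights are nonnegative by Theorem \ref{thm:positivity} and integral by Remark \ref{rem:integral}.

By \cite{FuS}, every class $a\in A^k(\Sigma_V)$ defines a balanced weight on the cones of codimension $k$, and products of classes correspond to stable intersections. The weight of a cone $\kappa$ is the degree of the restriction of $a$ to the star of $\kappa$. This star is $\Sigma_U$ with $U=\kappa^\perp$. Balancing and stable intersection are local, and $f\mapsto f(\M_v)$ is a ring homomorphism $R/I\to A(\Sigma_V)$. So it suffices to show that the star of $L_w(\mu)$ at each $v\in V$ is the weighted fan of $\sigma_w(\M_v)$.

The star of the dual complex at $v$ is the normal fan of $\Delta(\M_v)$, which $\Sigma_V$ refines. Let $\kappa\in\Sigma_V$ have codimension $|w|$, and let $C$ be the face of $\Delta(\M_v)$ selected by its relative interior. The restriction of $\sigma_w(\M_v)$ to the star of $\kappa$ is $\sigma_w(C)$. If $\dim C=|w|$, its degree is $d_w(C)$. Otherwise the edges of $C$ span a subspace $U'$ of dimension less than $|w|$. Then $\sigma_w(C)$ comes from $A^{|w|}(\Sigma_{U'})=0$, and the weight is zero.
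\end{proof}

Positivity also constrains the subdivisions themselves, regular or not.

\begin{corollary}\label{cor:bound}
Suppose that $\Delta(\M)$ is subdivided into Coxeter matroid polytopes with maximal cells $C_1,\dots,C_s$. Then $d_w(\M)=\sum_id_w(C_i)$ for all $w\in W^P$ of length $\dim\Delta(\M)$. In particular, $0\le d_w(C_i)\le d_w(\M)$, and at most $d_w(\M)$ of the maximal cells have $d_w(C_i)\neq0$.
\end{corollary}

\begin{proof}
Let $U$ be the span of the edge directions of $\Delta(\M)$. For $x\in\M$, let $K_x\subseteq U$ be the cone spanned by $x-\Delta(\M)$. Let $J_x$ be the rational function $v\mapsto\int_{K_x}\exp(-\langle v,y\rangle)\,dy$, with the measure normalized by the root lattice. The dual of $K_x$ is the union of the chambers with $x(\ch)=x$. By the valuation property of exponential integrals \cite{Bar}, $J_x$ is the sum of $1/\prod_{\alpha\in\Pi(\ch)}\alpha$ over these chambers. Hence
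\beg{equation}\label{eq:vertex}
d_w(\M)=\sum_{x\in\M}(x\sigma_w)\,J_x .
\end{equation}
Every vertex of a cell lies in $\M$, and the corresponding cones of the cells containing $x$ subdivide $K_x$. This proves additivity. The rest follows from Theorem \ref{thm:positivity} and Remark \ref{rem:integral}.
\end{proof}

\subsection{Type $(A_{n-1},P_k)$}\label{sec:typeA}
Here $V=\{v\in\R^n:\sum_iv_i=0\}$, and the cells are matroids of rank $k$ on $n$ elements. Let $\sigma_w$ be the top Chern class of the quotient bundle on $\Gr(k,n)$. Modulo $I$, it is the complete symmetric polynomial of degree $n-k$ in $v_1,\dots,v_k$, and it also equals $(-1)^{n-k}v_{k+1}\cdots v_n$.

A cell $C$ of dimension $n-k$ is a matroid with $k$ connected components. If $C$ has a loop $j$, the second expression shows that $\sigma_w(C)$ is a multiple of the linear function $v_j$, so $d_w(C)=0$. If $C$ has no loop, then every component has rank one. The orbit closure is then a product of $k$ projective spaces, and the first expression gives $d_w(C)=1$.

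Thus $L_w(\mu)$ consists of the polyhedra dual to the loopless cells of dimension $n-k$, each with weight one. This is Speyer's description of the tropical linear space of $\mu$ \cite{Spe08}; compare \cite{BEST}. For the hook-shaped Schubert class of degree $n-1$, the number $d_w$ is the $\beta$-invariant \cite{Spe09}. Corollary \ref{cor:bound} then specializes to Speyer's bound $\binom{n-2}{k-1}$ for the number of maximal cells.

\subsection{Type $(B_3,P_3)$}
The ambient polytope is the cube $[-\frac12,\frac12]^3$. There are two Schubert classes of degree three, namely
\[
\sigma_{(3)}\equiv\tfrac12v_1v_2v_3\qquad\text{and}\qquad\sigma_{(2,1)}\equiv\omega_3^3-\sigma_{(3)} .
\]
Since $\omega_3(\M)$ is the support function of $\Delta(\M)$, the sum $d_{(3)}+d_{(2,1)}$ is the normalized volume.

Consider the triangulation of the cube into five tetrahedra, which is induced by a point $\mu\in\Dr(B_3,P_3)$ \cite[Section 4.3]{GKL}. The polynomial $x\sigma_{(3)}$ equals $\pm\frac12v_1v_2v_3$ according to the parity of the vertex $x$. It is the same at all vertices of the central tetrahedron, so this cell has $(d_{(3)},d_{(2,1)})=(0,2)$. For a corner tetrahedron with apex $x$, the three other vertices carry $-x\sigma_{(3)}$. The four functions $J_{x'}$ sum to zero, so \eqref{eq:vertex} gives $d_{(3)}=2(x\sigma_{(3)})J_x=1$. Each corner therefore has coefficients $(1,0)$.

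It follows that $L_{(3)}(\mu)$ consists of four points of weight one, that $L_{(2,1)}(\mu)$ is one point of weight two, and that the cube has coefficients $(4,2)$. The union of the central tetrahedron and one corner is a Coxeter matroid without the strong exchange property \cite[Section 4.3]{GKL}. So it comes from no point of the flag variety of type $(B_3,P_3)$ \cite{CDFS}. Its Schubert coefficients are $(1,2)$.

\begin{thebibliography}{HSVV}

\bibitem[AHK]{AHK} K.~Adiprasito, J.~Huh, and E.~Katz, \emph{Hodge theory for combinatorial geometries}, Ann. of Math. \textbf{188} (2018), 381--452.

\bibitem[Bar]{Bar} A.~Barvinok, \emph{Integer points in polyhedra}, European Mathematical Society, 2008.

\bibitem[BEST]{BEST} A.~Berget, C.~Eur, H.~Spink, and D.~Tseng, \emph{Tautological classes of matroids}, Invent. Math. \textbf{233} (2023), 951--1039.

\bibitem[BF]{BF} A.~Berget and A.~Fink, \emph{Equivariant $K$-theory classes of matrix orbit closures}, Int. Math. Res. Not. (2022), arXiv:1904.10047.

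\bibitem[BGG]{BGG} I.~N.~Bernstein, I.~M.~Gelfand, and S.~I.~Gelfand, \emph{Schubert cells and the cohomology of the spaces $G/P$}, Russian Math. Surveys \textbf{28} (1973).

\bibitem[BGW]{BGW} A.~V.~Borovik, I.~M.~Gelfand, and N.~White, \emph{Coxeter matroids}, Birkh\"auser, 2003.

\bibitem[Bil]{Bil} L.~J.~Billera, \emph{The algebra of continuous piecewise polynomials}, Adv. Math. \textbf{76} (1989).

\bibitem[Bri]{Bri} M.~Brion, \emph{The structure of the polytope algebra}, Tohoku Math. J. \textbf{49} (1997).

\bibitem[Cat]{Cat} E.~Cattani, \emph{Mixed Lefschetz theorems and Hodge--Riemann bilinear relations}, Int. Math. Res. Not. (2008).

\bibitem[CDFS]{CDFS} K.~Calvert, A.~Dermenjian, A.~Fink, and B.~Smith, \emph{Quadratic exchange equations for Coxeter matroids}, arXiv:2511.13498.

\bibitem[CKS]{CKS} E.~Cattani, A.~Kaplan, and W.~Schmid, \emph{Degeneration of Hodge structures}, Ann. of Math. \textbf{123} (1986).

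\bibitem[Dem]{Dem} M.~Demazure, \emph{D\'esingularisation des vari\'et\'es de Schubert g\'en\'eralis\'ees}, Ann. Sci. \'Ecole Norm. Sup. \textbf{7} (1974).

\bibitem[FK]{FK} B.~Fleming and K.~Karu, \emph{Hard Lefschetz theorem for simple polytopes}, J. Algebraic Combin. \textbf{32} (2010).

\bibitem[FS]{FS} A.~Fink and D.~E.~Speyer, \emph{$K$-classes for matroids and equivariant localization}, Duke Math. J. \textbf{161} (2012), 2699--2723.

\bibitem[FuS]{FuS} W.~Fulton and B.~Sturmfels, \emph{Intersection theory on toric varieties}, Topology \textbf{36} (1997).

\bibitem[GK]{GK} M.~Grossberg and Y.~Karshon, \emph{Bott towers, complete integrability, and the extended character of representations}, Duke Math. J. \textbf{76} (1994).

\bibitem[GKL]{GKL} A.~Gross, K.~K\"uhn, and D.~Luber, \emph{Minuscule Coxeter Dressians}, arXiv:2512.09703.

\bibitem[GrS]{GrS} P.~Griffiths and W.~Schmid, \emph{Locally homogeneous complex manifolds}, Acta Math. \textbf{123} (1969).

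\bibitem[GS]{GS} I.~M.~Gelfand and V.~V.~Serganova, \emph{Combinatorial geometries and torus strata on homogeneous compact manifolds}, Russian Math. Surveys \textbf{42} (1987).

\bibitem[GZ]{GZ} V.~Guillemin and C.~Zara, \emph{1-skeleta, Betti numbers, and equivariant cohomology}, Duke Math. J. \textbf{107} (2001).

\bibitem[Ham]{Ham} J.~P.~Hamre, \emph{Schubert coefficients of sparse paving matroids}, arXiv:2406.05384.

\bibitem[H\"ar]{Har} M.~H\"arterich, \emph{The $T$-equivariant cohomology of Bott--Samelson varieties}, arXiv:math/0412337.

\bibitem[Hil]{Hil} H.~Hiller, \emph{Geometry of Coxeter groups}, Pitman, 1982.

\bibitem[HSVV]{HSVV} J.~P.~Hamre, B.~Schr\"oter, L.~Vecchi, and E.~Verkama, \emph{Chow classes of matroids and standard Young tableaux}, arXiv:2511.01711.

\bibitem[KK]{KK} B.~Kostant and S.~Kumar, \emph{The nil Hecke ring and cohomology of $G/P$ for a Kac--Moody group $G$}, Adv. Math. \textbf{62} (1986).

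\bibitem[Li]{Li} E.~Li, \emph{Schubert positivity for filtered bundles}, arXiv:2611.31862.

\bibitem[LP]{LP} M.~Larson and E.~Partida, \emph{Hodge theory for combinatorial projective bundles}, arXiv:2604.21925.

\bibitem[LS]{LS} M.~Larson and A.~Stapledon, \emph{Positivity properties of Schur classes}, arXiv:2609.13025.

\bibitem[LZ]{LZ} E.~Li and W.~Zheng, \emph{Hodge--Riemann relations for nef bundles}, arXiv:2610.37650.

\bibitem[McM]{McM} P.~McMullen, \emph{On simple polytopes}, Invent. Math. \textbf{113} (1993).

\bibitem[MS]{MS} D.~Maclagan and B.~Sturmfels, \emph{Introduction to tropical geometry}, American Mathematical Society, 2015.

\bibitem[Spe08]{Spe08} D.~E.~Speyer, \emph{Tropical linear spaces}, SIAM J. Discrete Math. \textbf{22} (2008).

\bibitem[Spe09]{Spe09} D.~E.~Speyer, \emph{A matroid invariant via the $K$-theory of the Grassmannian}, Adv. Math. \textbf{221} (2009).

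\bibitem[Spi]{Spi} H.~Spink, \emph{Combinatorial Bloch--Gieseker inequalities on toric surfaces}, arXiv:2611.24692.

\end{thebibliography}

\end{document}
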